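# Bernoulli Hamiltonian diffeomorphisms with nonzero Lyapunov exponents on every closed symplectic manifold of dimension at least six

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed connected symplectic manifold of dimension at least six carries a $C^\infty$ Hamiltonian diffeomorphism that is Bernoulli for the Liouville volume and has no zero Lyapunov exponent. More generally, the chaotic region can be any prescribed connected open set, with the map equal to the identity outside it.

## 1. Introduction

Does every closed connected symplectic manifold carry a smooth ergodic symplectomorphism? Can the map be Bernoulli, with all Lyapunov exponents nonzero?

**Previous results.** Katok [K2] answered both questions positively for surfaces. In higher dimensions the *volume-preserving* problem is solved. Brin, Feldman and Katok [BFK] constructed Bernoulli diffeomorphisms on every manifold, and Dolgopyat and Pesin [DP] made all exponents nonzero. Chen, Hu and Yang [CHY] obtained such maps near the identity in dimension at least five. These constructions are not symplectic. They transplant a model from a ball by a volume-preserving embedding of full measure, and symplectic embeddings of this kind are in general obstructed.

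In the symplectic category, the ergodic examples known to me in dimension greater than two require special manifolds:

- Products of surfaces carry products of Katok's maps.
- Torus actions allow the Anosov–Katok method [K1]. In particular, Le Roux and Seyfaddini [LS] obtained ergodic Hamiltonian diffeomorphisms on all closed toric manifolds.
- On manifolds with partially hyperbolic symplectomorphisms there are results on ergodicity [ABW] and on nonzero exponents [BC, Ma].

On an arbitrary closed symplectic manifold, $C^1$-generic symplectomorphisms are topologically transitive [ABC]. Also, Polterovich [Po] constructed strictly ergodic Hamiltonian *loops*, which give skew products on $S^1\times M$. To my knowledge, even the existence of a smooth ergodic symplectomorphism on an arbitrary $M$ was open in every dimension greater than two.

**Theorem.** *Let $(M,\omega)$ be a closed symplectic manifold of dimension $2n\ge6$, and let $V\subset M$ be a nonempty connected open set. There is a $C^\infty$ Hamiltonian diffeomorphism $f$ of $M$ such that:*

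1. *$f$ agrees with the identity to infinite order at every point of $M\setminus V$;*
2. *$f|V$ is Bernoulli for the normalized Liouville measure;*
3. *all $2n$ Lyapunov exponents are nonzero almost everywhere in $V$.*

Taking $V=M$ answers both questions in all dimensions $2n\ge6$. Dimension four is not covered by the method. Taking $V$ to be the complement of a Cantor set of positive volume gives essential coexistence, in the sense of [CHPZ], on each of these manifolds. Taking $M$ to be a large torus gives examples on every bounded connected open subset of $\mathbb R^{2n}$.

**Method.** The starting point is the idea of Chen, Hu, Pesin and Zhang [CHPZ]. They build a wild embedding of a model space by attaching infinitely many smaller and smaller limbs. They then make the dynamics so flat at the boundary that it extends smoothly by the identity.

Here the limbs serve to bypass symplectic rigidity. We fill $V$, up to a null set, by a connected family of shrinking neighborhoods of a hyperbolic Lagrangian surface (§2). Their geodesic flows give a partially hyperbolic map (§3). We then remove its $2n-2$ zero exponents (§4) and make it ergodic (§§5–6).

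Section 4 draws on Dolgopyat's standard pairs [D] and on the use of a fast unstable direction in [BC]. Section 5 uses perturbations along homoclinic channels, in the spirit of [NT, DLS]. Exhaustion by growing ergodic components appears in [HPT].

**Quoted results.** Besides standard symplectic and hyperbolic theory, we use three theorems.

- **Givental [G].** The closed nonorientable surface of Euler characteristic $-4$ has a Lagrangian embedding in $\mathbb R^4$.
- **Burns–Wilkinson [BW, Theorem 5.1], with the Hopf argument.** Consider a $C^2$ volume-preserving, partially hyperbolic, center bunched diffeomorphism of a closed manifold. The Lebesgue density points of any invariant measurable set form a union of strong stable leaves, and also a union of strong unstable leaves.
- **Pesin [Pe].** Let a $C^2$ diffeomorphism of a closed manifold preserve a smooth volume. If, on an invariant set of positive volume, all its powers are ergodic and all exponents are nonzero, then it is Bernoulli on that set.

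**Notation.** The Liouville measure $m$ is normalized by $m(V)=1$. Fix a metric compatible with $\omega$. For a linear map $A$ and a subspace $L$, put
$$\mu(A|L)=\min\{|Av|:v\in L,\ |v|=1\}.$$
We write $\angle(L,L')$ for the least angle between nonzero vectors of $L$ and $L'$.

## 2. A symplectic filling of $V$

Let $\Sigma\subset\mathbb R^4$ be Givental's surface, with a metric of curvature $-1$. Put
$$X=T^*\Sigma\times\mathbb C^{n-3},\qquad \xi=(q,p,w),\qquad P(\xi)=|p|^2+\sum_i|w_i|^4 .$$
The level sets of $P$ are compact and connected. Weinstein's neighborhood theorem and a dilation give a symplectic embedding $j$ of $\{P<2\}$ into the interior of a closed ball $B\subset(\mathbb R^{2n-2},\omega_0)$ centered at $0$. For $t>0$,
$$j_t(q,p,w)=t\,j(q,t^{-2}p,t^{-1}w)$$
is a symplectic embedding of $\{P<2t^4\}$ into $tB$. The form $\beta=\frac12\omega_0(j,dj)|_\Sigma$ is closed. We also write $\beta$ for its pullback to $X$.

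**Proposition 2.1.** *There are a connected open symplectic surface $Z$, smooth functions $t,\rho:Z\to(0,\infty)$, and a symplectic embedding of*
$$U=\{(\xi,z)\in X\times Z:P(\xi)<\rho(z)\},\qquad \Omega=\omega_X+\omega_Z+d(t^2)\wedge\beta,$$
*onto a subset of $V$ of full measure. Moreover:*

- *(a) The sets $\{\rho\ge\delta\}$, $\delta>0$, are compact.*
- *(b) $d\rho\ne0$ almost everywhere, and $\rho$ has no nondegenerate saddle.*
- *(c) $dt$ is supported in a locally finite disjoint union of compact annuli. On each of them $\omega_Z=dI\wedge d\theta$, and $t,\rho$ depend only on $I$.*
- *(d) One of these annuli contains a circle $I=I_*$ near which $t$ is constant, with $\rho'(I_*)=0\ne\rho''(I_*)$.*

*Proof.* **Step 1: changing the scale across an annulus.** The pullback of $\omega_0$ under $(\xi,t)\mapsto j_t\xi$ is $\omega_X+dt\wedge\lambda_t$, where $\lambda_t=\omega_0(\partial_tj_t,dj_t)$ is closed. On $\Sigma$ we have $\lambda_t=2t\beta$. Since $\{P<2t^4\}$ deformation retracts to $\Sigma$, we can write $\lambda_t=2t\beta+dS_t$ with $S_t$ smooth in $(t,\xi)$. For any positive function $t=t(I)$, the embedding
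$$(\xi,I,\theta)\longmapsto\big(j_{t(I)}\xi,\ I,\ \theta-t'(I)S_{t(I)}(\xi)\big)\tag{2.1}$$
therefore pulls $\omega_0+dI\wedge d\theta$ back to $\Omega$. Where $t$ is constant, it is $j_t\times\mathrm{id}$.

**Step 2: blocks and tubes.** A *block of scale $r$* is a copy of
$$rB\times\{z\in\mathbb C:r\le|z|\le6r\}$$
in a Darboux chart of $V$. On the annulus we use $I=|z|^2/2$ and $\theta=\arg z$. The *bulk* of the block is $j_r\{P<r^4/2\}\times\{3r<|z|<4r\}$. It has a fixed proportion of the volume of the block. Using small cubes in Darboux charts, we find in any nonempty open subset of $V$ finitely many disjoint blocks whose bulks fill at least a fixed proportion $c_n>0$ of that subset.

We also need charts along arcs. Suppose that near each end of an embedded arc we have a Darboux chart with values in $\mathbb R^{2n-2}\times\mathbb R^2$, identifying the arc with the corresponding end of $\{0\}\times[0,1]\times\{0\}$. Then the two germs extend to a Darboux chart around the whole arc. Indeed, the stabilizer of a nonzero vector in $Sp(2n,\mathbb R)$ is connected, so the coordinate frames extend to a symplectic frame along the arc containing its velocity. Extend this frame to a tubular chart, and apply Moser's argument relative to the arc and to neighborhoods of its ends.

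**Step 3: joining blocks.** We build a chain of blocks joined by tubes. On the zone $3r\le|z|\le4r$ of each block, put $t=r$. Let $\rho$ there be radial, with values in $[r^4/2,r^4)$ and with one critical circle, a nondegenerate maximum. On the zone $4r\le|z|\le6r$ of the first block, put $t=r$ and let $\rho$ decrease radially to zero.

Once $t$ and $\rho$ are defined on the whole base of a block or tube, its *retained piece* is the image of $\{P\le\rho\}$ under (2.1), or under $j_t\times\mathrm{id}$ for a tube. At each stage the *occupied set* consists of:

- the whole last block $\mathbf B$ of the chain;
- the retained pieces of all earlier blocks and tubes;
- finitely many waiting blocks, disjoint from each other and from the chain.

Its complement in $V$ is the *free set*. Step 4 shows that the free set is connected.

Let $\mathbf B$ have scale $r$, and let $\mathbf B'$ be a waiting block of scale $r'$. Join the point $(0,r)\in\mathbf B$ to $(0,6r')\in\mathbf B'$ by an embedded arc that is radial near its ends and has its interior in the free set. By Step 2, for small $\epsilon<\min(r,r')$ the arc thickens to a symplectic tube
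$$\epsilon B\times[0,1]\times[-\epsilon,\epsilon]$$
meeting the occupied set only in its two end faces. Near each end, the coordinate in $\epsilon B$ agrees with that of the block, and the last two coordinates are $(\mathrm{const}-I,-\theta)$.

Let $\Pi$ be the surface formed by the strip $[0,1]\times[-\epsilon,\epsilon]$ and the adjacent zones $r\le|z|\le2r$ and $5r'\le|z|\le6r'$. Put $t=\epsilon$ on $\Pi$. On the zones $2r\le|z|\le3r$ and $4r'\le|z|\le5r'$, interpolate $t$ radially and monotonically. Extend $\rho$ radially over these two zones, with $0<\rho<t^4$ and finitely many critical circles, none on their boundaries.

The surface $\Pi$ has three boundary curves: $|z|=2r$, $|z|=5r'$, and a third curve with corners. Extend $\rho$ continuously over $\Pi$, with $0\le\rho<\epsilon^4$, so that it vanishes exactly on the third curve. Away from that curve, take it smooth with finitely many critical points, all nondegenerate.

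Near each saddle write $\rho=c+xy$, and replace it by $c+xy\,\psi(x^2+y^2)$. Here $\psi$ is nondecreasing, vanishes only at $0$, and equals $1$ outside a small interval. This creates no new critical point and makes the Hessian at the saddle zero.

Finally, replace $\mathbf B$ and the tube by their retained pieces. The new last block is $\mathbf B'$.

**Step 4: the free set is connected.** If a compact subset $A$ of a connected manifold has an open neighborhood $O$ with $O\setminus A$ connected, then the complement of $A$ is connected. This is because every component of the complement meets $O\setminus A$.

To apply this to the chain, enlarge the last block slightly. Enlarge the retained pieces to $\{P<\rho+\eta\}$ over a slightly larger surface, extending $\rho$ by zero across the boundary curves where it vanishes. By compactness, the charts remain jointly injective for small enlargements. In each of these two open sets, the unoccupied part projects onto a connected surface with connected fibers, because the levels of $P$ are connected. So both unoccupied parts are connected. They also intersect, and the criterion applies. It then applies successively to the waiting blocks.

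**Step 5: exhaustion.** Start with one block. In round $k$, let $V_k$ be the free set. Choose waiting blocks in $V_k$ whose bulks have total measure at least $c_nm(V_k)$, and join them one after another.

Bulks are retained, so they are pairwise disjoint. Hence $\sum m(V_k)<\infty$, and the scales of the blocks tend to zero. Let $Z$ be the interior of the infinite chain of annuli and strips. The charts define a symplectic embedding of $U$. Up to a null set, the complement of its image lies in the union of $V_k$ and the last block at the start of round $k$. So the image has full measure. Property (a) follows from $\rho<t^4$ and the decay of the scales. Properties (b)–(d) hold by construction. ∎

## 3. The unperturbed flow

Identify $U$ with its image, and put $H=\rho-P$. The sets $\{H\ge\delta\}$, $\delta>0$, are compact.

Choose smooth functions $\chi_k$ that vanish on $(-\infty,1/k]$ and have positive derivative on $(1/k,\infty)$. If $a_k>0$ decrease fast enough and $\chi=\sum a_k\chi_k$, then
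$$\Phi=-\chi(H)$$
extends by zero to a smooth function on $M$, flat on $M\setminus U$. Also $\chi'>0$ on $(0,\infty)$. Let $\varphi^s$ be the Hamiltonian flow of $\Phi$. Our sign convention is that $|p|$ generates the geodesic flow.

Put $I_0=|p|$ and $I_i=|w_i|^2/2$. Let $Y$ be the unit cotangent bundle of $\Sigma$. Then
$$U_*=U\setminus\{p=0\}=Y\times D,\qquad D=\{(I_0,w,z):I_0>0,\ H>0\}.$$
This set is connected and has full measure in $V$. Let $\pi:U_*\to Y$ be the projection.

### Product coordinates

Let $\mathcal R_b:Z\to Z$ rotate each circle in the annuli of (c) by the angle $b\,(t^2)'(I)$, and be the identity elsewhere. It preserves $\rho$. On the universal cover of $\Sigma$, write $\beta=db$. The change of variable $z\mapsto\mathcal R_{b(q)}z$ turns $\Omega$ into $\omega_X+\omega_Z$ and leaves the formula for $H$ unchanged. We call these *product coordinates*. In them, a deck transformation acts on $Z$ by $\mathcal R_b$, where $b$ is the corresponding period of $\beta$.

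In product coordinates, $\varphi^s$ follows the geodesic flow at speed
$$v_0=2I_0\chi'(H)>0.$$
It rotates $w_i$ at angular speed $8I_i\chi'(H)$, and follows the Hamiltonian flow of $\rho$ at speed $-\chi'(H)$. All these speeds are first integrals.

The horocycle directions in the first factor define invariant line bundles $E_0^u,E_0^s$ on $U_*$, with rates $e^{\pm v_0s}$. Their symplectic complement $E^c_0$ is the preimage under $d\pi$ of the geodesic direction.

**Lemma 3.1.** *On each compact invariant subset of $U_*$, $\|D\varphi^s|E_0^c\|=e^{o(|s|)}$ uniformly.*

*Proof.* Every ergodic measure of the flow of $\rho$ on $\{\rho\ge\delta\}$ has zero exponents. At a fixed point this follows from (b). Otherwise the flow direction has exponent zero, and area preservation forces the other exponent to vanish. The uniform growth rate of the derivative is the supremum of the top exponents of ergodic measures, so it is zero.

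Differentiating the speeds contributes only polynomial factors. Returning to a fundamental domain applies some $\mathcal R_b$ with $|b|\le C(1+|s|)$, which contributes another polynomial factor. ∎

### The core and the exhaustion

Near the circle in (d), $\Phi$ is a function of the $n-1$ actions $(I_0,\dots,I_{n-3},I)$. Its Hessian is nondegenerate at $(0,\dots,0,I_*)$. Choose a nearby closed box of actions on which the Hessian is nondegenerate and $I_0,\dots,I_{n-3}>0$. The *core* is the invariant set
$$K_0=Y\times\mathbb T^{n-2}\times\text{box}.$$
Put $m_0=m(K_0)$. A slightly smaller box gives an invariant set $K_0'\subset\operatorname{int}K_0$ with $m(K_0')\ge0.99\,m_0$.

On the core, count the geodesic direction among the angle directions. With respect to $E_0^u$, $E_0^s$, the angles and the actions,
$$D\varphi^s=e^{v_0s}\oplus e^{-v_0s}\oplus\begin{pmatrix}1&s\operatorname{Hess}\Phi\\0&1\end{pmatrix}.\tag{3.1}$$
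Let $W$ be the Lagrangian distribution on $K_0$ spanned by $E_0^s$ and the angle directions.

The function $G=I_0H$ is a first integral with compact superlevel sets in $U_*$. A *domain* will mean a component $K$ of $\{G\ge\delta\}$, where $\delta>0$ is a regular value, such that $K_0\subset\operatorname{int}K$. Domains have the form $Y\times D_K$, have connected interior, and exhaust $U_*$. They are invariant under the flow and under motion along $E^u_0$ and $E^s_0$.

### A closed geodesic and its homoclinic orbits

Fix a closed orbit $\gamma_0\subset Y$ of the geodesic flow with $\int_{\gamma_0}\beta=0$. For example, take the primitive geodesic underlying a nontrivial commutator. Let $\ell_0$ be its length. Product coordinates identify
$$\Gamma_0=\pi^{-1}\gamma_0\quad\text{with}\quad(\mathbb R/\ell_0\mathbb Z)\times D.$$
By (b) and Sard's theorem, almost all of $\Gamma_0$ is fibered by invariant $(n-1)$-tori. Each torus is obtained by fixing $I_0,\dots,I_{n-3}$ and a component of a regular level of $\rho$. The maps $\mathcal R_b$ preserve each torus.

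**Lemma 3.2.** *For almost every $T>0$ the following holds for all integers $r\ge1$: every $\varphi^{rT}$-invariant measurable subset of $\Gamma_0$ is a union of these tori, up to a null subset of $\Gamma_0$.*

*Proof.* The frequency vector of the flow is
$$\chi'(H)\big(2I_0/\ell_0,\ 4I_1/\pi,\dots,4I_{n-3}/\pi,\ -1/\mathrm{per}(z)\big),$$
where $\mathrm{per}(z)$ is the period under the flow of $\rho$. Its scalar product with any nonzero integer vector is nonzero almost everywhere. By Fubini's theorem, for almost every $T$ all these products, multiplied by $T$, are irrational almost everywhere. Then $\varphi^{rT}$ is ergodic on almost every torus. ∎

**Lemma 3.3.** *There is $\alpha_1>0$ with the following property. Consider a continuous family of paths starting at a point $y\in Y$, indexed by $(a,b)\in\mathbb R^2$, each consisting of two $C^1$ legs of signed lengths $a$ and $b$. Suppose the first leg makes angle less than $\alpha_1$ with the stable horocycle direction, and the second makes angle less than $\alpha_1$ with the unstable one. Then some path ends on $\gamma_0$.*

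*Proof.* First consider exact horocycles, lifted to the hyperbolic plane. The first leg fixes the forward endpoint of the geodesic and moves the backward endpoint to any other point. The second leg does the reverse. So we can reach a suitable lift of $\gamma_0$, and the end of the path crosses $\gamma_0$ transversally as a function of $(a,b)$.

By compactness of $Y$, this can be done with bounded $(a,b)$ and uniform transversality. For small $\alpha_1$, Gronwall's inequality shows that the perturbed endpoint map is uniformly close to the exact one on bounded sets. The intersection persists by degree theory. ∎

We take $\alpha_1$ so small that lines within $\alpha_1$ of the stable direction are transverse to the weak unstable plane.

The orbit $\gamma_0$ has a transverse homoclinic orbit, and so lies in a horseshoe. Let the symbol $0$ denote a turn around $\gamma_0$, and let $1$ denote a fixed homoclinic excursion. For $j\ge1$, let $\gamma_j$ be the orbit coded by $0^\infty1^j0^\infty$. The closure $\Lambda$ of $\bigcup\gamma_j$ is a countable union of orbits, hence a compact null set. Each $\gamma_j$ is isolated in $\Lambda$ by the cylinder $[01^j0]$.

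Consequently there are $\tau_*>0$ and pairwise disjoint open sets $N_j\subset Y$, all avoiding a fixed neighborhood of $\gamma_0$, with
$$N_j\cap\Lambda=\gamma_j\big((-\tau_*,\tau_*)\big).\tag{3.2}$$

## 4. Nonzero exponents that survive perturbation

### Bunched maps and jets

Call a symplectomorphism $f$ *bunched* on a compact invariant set $K$ if the following holds. There are continuous invariant line bundles $E_f^u,E_f^s$ spanning a symplectic plane, and their symplectic complement $E_f^c$ satisfies
$$\|Df^N|E_f^c\|^2\big/\|Df^N|E_f^u\|\to0\quad\text{uniformly on }K\text{ as }N\to\infty.$$
Write $E_f^{cs}=E_f^c\oplus E_f^s$.

Since $f$ is symplectic, $Df^N|E^c_f$ and its inverse have comparable norms. Also, the stable rate is comparable to the reciprocal of the unstable rate. Thus high iterates of $f$ are partially hyperbolic and center bunched in the sense of [BW]. By the cone criterion, a $C^1$-close symplectomorphism preserving $K$ is again bunched, with a nearby splitting. By Lemma 3.1, each $\varphi^T$ with $T>0$ is bunched on every domain.

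**Lemma 4.1.** *Let $f$ be bunched on $K$, and let $\alpha>0$. There is $c>0$ such that, whenever a Lagrangian plane $L$ contains a unit vector $e$ with $\angle(e,E_f^{cs})\ge\alpha$,*
$$\mu(Df^N|L)\ge c\,\|Df^N|E_f^c\|^{-1}\qquad(N\ge0).$$
*The same holds for the flow $\varphi^s$.*

*Proof.* For $v=v_u+v_c+v_s\in L$,
$$0=\omega(v,e)=\omega(v_s,e_u)+\omega(v_u,e_s)+\omega(v_c,e_c).$$
Hence $|v_s|\le C(|v_u|+|v_c|)$. The unstable and central components each satisfy the asserted lower bound, and the angles of the splitting are bounded below. ∎

Fix a connection $\nabla$ preserving the metric and $\omega$. A *decorated curve* is a parametrized immersed curve $x(u)$ together with a field of Lagrangian planes $L(u)\ni x'(u)$. Its *jet* at a point is $(x,e,L,\kappa,Q)$, where
$$e=\frac{x'}{|x'|},\qquad \kappa=\frac{\nabla_ux'}{|x'|^2},\qquad Q(v)=\frac{\omega(v,\nabla_uv)}{|x'|}.$$
Here $v$ is a section of $L$. Since $L$ is Lagrangian, $Q$ is a well-defined quadratic form on $L$. It is the derivative of $L$ with respect to arclength. The *size* of the jet is $\sigma=|\kappa|+\|Q\|$. It bounds the arclength derivatives of $e$, $L$ and $\log|x'|$.

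We call any tuple of this type a jet. A symplectomorphism with derivative $A$ acts on jets by
$$\kappa\mapsto\frac{A\kappa+(\nabla_eA)e}{|Ae|^2},\qquad Q_{\rm new}(Av)=\frac{Q(v)+\omega(Av,(\nabla_eA)v)}{|Ae|}.$$
Therefore
$$\sigma_{\rm new}\le a\sigma+b,\qquad a=\max\Big\{\frac{\|A\|}{|Ae|^2},\ \frac1{\mu(A|L)^2|Ae|}\Big\},\tag{4.1}$$
where $b$ is bounded in terms of the $C^2$ norm of the map. If $f$ is bunched, Lemma 4.1 shows that the coefficient $a$ for $f^N$ tends to zero, uniformly over jets with $\angle(e,E_f^{cs})\ge\alpha$.

Fix narrow closed cones $\mathcal C^u,\mathcal C^s$ around $E_0^u,E_0^s$ over $K_0$. We require that a line in $\mathcal C^u$ and a line in $\mathcal C^s$ always span a symplectic plane whose symplectic complement is transverse to $E_0^u\oplus E_0^s$.

Some time-$s$ map of the flow preserves $\mathcal C^u$ and has $a\le\frac12$ there. Iterating (4.1), we get constants $C_1,c_1>0$ such that, for all $T\ge0$ and all jets over $K_0$ with $e\in\mathcal C^u$, the image under $\varphi^T$ satisfies
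$$\sigma_{\rm new}\le C_1e^{-c_1T}\sigma+C_1.\tag{4.2}$$
Put $R=C_1+2$. This constant does not depend on $T$ or on the perturbation chosen next.

### A rapidly oscillating shear

By (3.1), a long time map of the flow expands every Lagrangian plane that is uniformly transverse to $W$. We now arrange this transversality along most of each unstable curve. Given a symplectomorphism $g$ preserving $K_0$ and a number $\varepsilon>0$, define an open subset of the Lagrangian Grassmannian bundle $\mathcal L\to M$ by
$$\mathrm{Bad}=\{(x,L):x\in\operatorname{int}K_0,\ \angle(Dg\,L,W(gx))<\varepsilon\}.$$

**Lemma 4.2.** *Every $C^1$ neighborhood of the identity contains a Hamiltonian diffeomorphism $g$, supported in $\operatorname{int}K_0'\setminus\pi^{-1}\Lambda$, with the following property. There are $\varepsilon>0$, finitely many disjoint open sets $O_i\subset K_0$, compact sets $O_i'\subset O_i$, and lengths $\ell_i>0$ such that:*

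- *$m(K_0\setminus\bigcup O_i')<m_0/20$;*
- *every arc of length $\ell_i$ meeting $O_i'$ lies in $O_i$;*
- *if such an arc is decorated, has size at most $R$, and has tangent within angle $\varepsilon$ of $E_0^u$, then at most $1/20$ of its parameter interval is mapped into $\mathrm{Bad}$.*

*Proof.* Fix a point $o\in\operatorname{int}K_0'\setminus\pi^{-1}\Lambda$. Choose Darboux coordinates $(x,y)\in\mathbb R^n\times\mathbb R^n$ at $o$ with $W(o)=\{dy=0\}$. A unit vector in $E_0^u(o)$ has nonzero $y$-component. After a change $(x,y)\mapsto(x+Sy,y)$ with $S$ symmetric, we may assume that its $x$-component $\zeta$ has rationally independent entries.

Fix a small $\eta>0$. For $\vartheta\in\mathbb T^n$ put
$$A_\vartheta=\begin{pmatrix}1&0\\ \eta\operatorname{diag}(\cos\vartheta_j)&1\end{pmatrix}.$$
Let a Lagrangian plane $L$ be the column space of $\binom{M_1}{M_2}$. Then $A_\vartheta L$ is transverse to $W(o)$ exactly when
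$$\det\big(M_2+\eta\operatorname{diag}(\cos\vartheta_j)M_1\big)\ne0.$$
This is a nonzero polynomial in the cosines, since $\det(M_2+iM_1)\ne0$ for a Lagrangian plane. So transversality holds for almost every $\vartheta$.

By compactness of the Grassmannian, there is $\varepsilon>0$ such that, for every $L$, the set $\{\vartheta:\angle(A_\vartheta L,W(o))\le3\varepsilon\}$ has Haar measure less than $1/40$. The linear flow with velocity $\zeta$ is uniquely ergodic. Hence there is $\ell$ such that, for every $L$, every orbit segment of duration $\ell$ spends less than $1/30$ of its time where this angle is at most $2\varepsilon$.

Now consider the shear
$$(x,y)\mapsto\big(x,\ y+\eta\delta\sin(x/\delta)\big),$$
with the sine taken componentwise. Its derivative is $A_{x/\delta}$. Along a decorated arc of length $\ell\delta$ and size at most $R$, the plane $L$ changes by $O(\delta)$ and the speed changes by a factor $1+O(\delta)$. If the arc is close enough to $o$ and its tangent is close enough to $E_0^u$, the phase $x/\delta$ stays as close as we wish to a linear orbit segment of duration $\ell$. So the last conclusion holds for this shear on a fixed neighborhood of $o$, for all small $\delta$, after decreasing $\varepsilon$. Decreasing $\varepsilon$ further preserves that conclusion.

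Choose finitely many disjoint open sets $O_i\subset\operatorname{int}K_0'\setminus\pi^{-1}\Lambda$, each inside one such neighborhood, and compact subsets $O_i'$ satisfying the measure bound. Take the least of the corresponding numbers $\varepsilon$.

In $O_i$, multiply the Hamiltonian $\pm\eta\delta^2\sum_j\cos(x_j/\delta)$ of the shear by a cutoff with values in $[0,1]$, equal to $1$ near $O_i'$. Its $C^2$ norm is at most $C\eta+O(\delta)$, where $C$ does not depend on the cutoff. The time-one map $g$ of the sum is therefore as $C^1$-close to the identity as required, if $\eta$ was chosen small in each chart. For small $\delta$ it equals the shear on a fixed neighborhood of $O_i'$. Put $\ell_i=\ell\delta$, with the $\ell$ of that chart. ∎

Fix such $g$ and $\varepsilon$, with $g$ so close to the identity and $\varepsilon$ so small that, over $K_0$:

- $Dg$ maps vectors within angle $\varepsilon$ of $E_0^u$ into $\mathcal C^u$;
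- $Dg^{-1}E_0^s$ lies in the interior of $\mathcal C^s$, and projects to a line at angle less than $\alpha_1$ from the stable horocycle direction.

Shrink the sets $N_j$, keeping (3.2), so that they avoid $\pi(\operatorname{supp}g)$. Put
$$F=\varphi^T,\qquad f_0=F\circ g,$$
where $T$ is large and satisfies Lemma 3.2.

### Admissible maps

Let $K$ be a domain. A symplectomorphism $f$ of $M$ is *$K$-admissible* if $f=F$ outside $K$ and the following hold.

- **(A1)** $f$ is bunched on $K$.
- **(A2)** $d\pi E_f^u$ and $d\pi E_f^s$ are lines at angle less than $\alpha_1$ from the corresponding horocycle directions.
- **(A3)** $\angle(E_f^u,E_0^u)<\varepsilon$ on $K_0$.
- **(A4)** There is $R'<R$ with this property. For all $\sigma_0,\alpha>0$ and all sufficiently large $N$, if a jet over $K$ has size at most $\sigma_0$, has $\angle(e,E_f^{cs})\ge\alpha$, and has its $f^N$-image over $K_0$, then that image has size at most $R'$.

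**Lemma 4.3.** *(i) A $K$-admissible map is admissible for every larger domain. (ii) Admissibility is $C^2$-open among symplectomorphisms equal to $F$ outside $K$. (iii) For large $T$, the map $f_0$ is admissible for every domain.*

*Proof.* (i) Outside $\operatorname{int}K$, use the splitting of $F$. The two splittings agree on $\partial K$ by uniqueness of dominated splittings. Orbits meeting $K_0$ stay in $K$, so (A4) is unchanged.

(ii) Only (A4) needs proof. Choose a narrow cone around $E_f^u$ and an integer $N'$ such that, for all $\tilde f$ near $f$, the map $\tilde f^{N'}$ preserves this cone and satisfies (4.1) there with $a\le\frac12$ and a common $b$. Under $\tilde f$, the jets considered in (A4) therefore enter, in uniformly bounded time, a fixed compact set $\mathcal J$ of jets transverse to $E_f^{cs}$, and they stay in it. The set $\mathcal J$ does not depend on $\tilde f$, $\sigma_0$ or $\alpha$.

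By (A4) for $f$, there is $N''$ such that the jets of $f^{N''}\mathcal J$ lying over $K_0$ have size at most $R'$. Since $\mathcal J$ and $K_0$ are compact, the same holds for $\tilde f^{N''}$ with the bound $(R+R')/2$, if $\tilde f$ is $C^2$-close to $f$. This is (A4) for $\tilde f$.

(iii) Outside the invariant set $\operatorname{int}K_0'$ we have $f_0=F$, so it suffices to work on $K_0$. By (3.1) and the cone criterion, $f_0$ has invariant line bundles satisfying
$$E^u_{f_0}\to E_0^u,\qquad E^s_{f_0}\to Dg^{-1}E_0^s\qquad(T\to\infty)$$
uniformly. The first is expanded by at least $ce^{cT}$.

Their symplectic complement is invariant and uniformly transverse to $E_0^u\oplus E_0^s$. The norm of a vector in it is thus comparable to the norm of its $E_0^c$-component. So (3.1) gives $\|Df_0|E^c_{f_0}\|\le CT$. This proves (A1)–(A3).

For (A4), after a bounded number of iterates $e$ stays within angle $\varepsilon$ of $E^u_0$. From then on, (4.1) and (4.2) give
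$$\sigma_{\rm new}\le C_1e^{-c_1T}C_g(\sigma+1)+C_1,$$
with $C_g$ independent of $T$. For large $T$, the size is eventually below $C_1+1<R$. ∎

By (3.1) and Lemma 4.1, we may also take $T$ so large that $\log T\ge5$ and, over $K_0$,
$$\begin{aligned}\mu(Df_0|L)&\ge c/T>T^{-2}&&\text{if }\angle(L,E_0^u)\le\varepsilon,\\ \mu(Df_0|L)&\ge c\varepsilon T-C>T^{1/2}&&\text{if }\angle(Dg\,L,W)\ge\varepsilon.\end{aligned}\tag{4.3}$$
From now on $T$ is fixed.

**Proposition 4.4.** *There are a domain $K_1$, an integer $N$ and a number $\varepsilon'>0$ with the following property. Suppose $K\supset K_1$ is a domain, $f$ is $K$-admissible, and*

**(A5)** *$d_{C^1}(f,f_0)<\varepsilon'$, and $\angle(E_f^u,E_{f_0}^u)<\varepsilon'$ on $K_1$.*

*Then there is an $f$-invariant measure $\nu$ on $\mathcal L$, projecting to $m|K$, such that*
$$\int\log\mu(Df^N|L)\,d\nu\ge Nm_0/2.\tag{4.4}$$

*Proof.* **The measure.** Through each $x\in K$ take the integral arc of $E_0^u$ centered at $x$, parametrized by $[-1,1]$ with unit speed in $Y$. Horocycle motion preserves volume. So averaging the normalized parameter measures of these arcs against $m|K$ gives $m|K$.

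Decorate the arcs, measurably in $x$, with uniformly bounded size. For instance, in product coordinates take the sum of $E^u_0$, the geodesic direction, and a constant Lagrangian plane in the remaining factors. This defines a measure $\nu_0$ on $\mathcal L$ over $m|K$. Let $\nu$ be a weak limit of the Cesàro averages of $\nu_k=f^k_*\nu_0$. It is invariant and projects to $m|K$.

By (A2), $\omega(E^u_0,E^s_f)\ne0$. That is, $E_0^u$ is transverse to $E_f^{cs}$. Hence the iterated arcs are uniformly expanded, and their tangents converge uniformly to $E_f^u$. In particular, $L\supset E_f^u$ holds $\nu$-almost everywhere.

For large $k$, (A3) and (A4) allow us to apply Lemma 4.2 to the $k$th iterates of the arcs. Fix $i$, and cut each iterated arc into pieces of length $\ell_i$ and one shorter remainder. The parameter length of the remainder tends to zero. The pieces meeting $O_i'$ lie in $O_i$, so
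$$\nu_k(\mathrm{Bad}\text{ over }O_i')\le m(O_i)/20+o(1).$$
Sum over $i$ and add $m(K_0\setminus\bigcup O_i')$. Since $\mathrm{Bad}$ is open, we obtain
$$\nu(\mathrm{Bad})\le m_0/10.\tag{4.5}$$

**The constants.** Choose $K_1$ with
$$m(V\setminus K_1)\log(\|Df_0\|_\infty+1)<m_0/4.$$
On the closure of $K_1\setminus K_0'$ we have $f_0=F$. By Lemmas 3.1 and 4.1, there is $N$ such that on this set
$$\log\mu(Df_0^N|L)>-Nm_0/4\quad\text{whenever }L\supset E_0^u.$$
Choose $\varepsilon'$ so small that (A5) implies all of the following:

- the last inequality holds for $f$ and all $L\supset E_f^u$;
- the bounds $T^{-2}$ and $T^{1/2}$ in (4.3) hold for $f$;
- $\|Df\|_\infty\le\|Df_0\|_\infty+1$;
- $f^j(K_0')\subset\operatorname{int}K_0$ for $0\le j\le N$.

**The integral.** The function $\mu$ is supermultiplicative along orbits in $\mathcal L$. So for $\nu$-almost every $(x,L)$ with $x\in K_0'$,
$$\log\mu(Df^N|L)\ge\log T\sum_{j<N}\Big(\tfrac12-\tfrac52\mathbf 1_{\rm Bad}\big(f^j(x,L)\big)\Big).$$
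By invariance and (4.5), the integral over $K_0'$ is at least
$$N(0.495-0.25)\,m_0\log T\ge Nm_0.$$
The integral over $K_1\setminus K_0'$ is at least $-Nm_0/4$. So is the integral over $K\setminus K_1$, because a symplectic linear map and its inverse have the same norm. This proves (4.4). ∎

## 5. Ergodicity on a domain

For $j\ge1$ let $\Gamma_j=\pi^{-1}\gamma_j$. Product coordinates along a lift of $\gamma_j$ identify this immersed symplectic submanifold with $\mathbb R\times D$. The induced form is the same for all $j$. The map $F$ advances the first coordinate $\theta_0$ by $Tv_0$.

Each $x\in\Gamma_j$ lies on the strong unstable $F$-leaf of a point $p_-(x)\in\Gamma_0$, and on the strong stable $F$-leaf of a point $p_+(x)\in\Gamma_0$. The description of the deck transformations gives
$$p_\pm(\theta_0,I_0,w,z)=(\theta_0+a_\pm,\ I_0,\ w,\ \mathcal R_{b_\pm}z),\tag{5.1}$$
with constants $a_\pm,b_\pm$ depending on $j$.

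We consider maps
$$f=F\circ g\circ h,\qquad h=\text{the time-one map of }\textstyle\sum_j\Psi_j.\tag{5.2}$$
Here $\Psi_j\in C_c^\infty(\pi^{-1}N_j)$, the Hamiltonian vector field of $\Psi_j$ is tangent to $\Gamma_j$, and the sum converges in $C^\infty(M)$. Such a map equals $F$ near $\Gamma_0$. By (3.2), on $\Gamma_j$ it is the time-one map of $\Psi_j|\Gamma_j$ followed by $F$.

Let $K=Y\times D_K$ be a domain. Choose $0<\tau<\tau_*$ with $2\tau<T\min_Kv_0$, and put
$$\Delta=(-\tau,\tau)\times\operatorname{int}D_K.$$
Choose a countable family $\mathcal F\subset C_c^\infty(\Delta)$ whose Hamiltonian vector fields span every tangent space of $\Delta$. We say that (5.2) *stirs $K$* if, for each $\psi\in\mathcal F$, there is a sequence of indices $j$ along which
$$\Psi_j|\Gamma_j=s_j\psi,\qquad s_j>0,\quad s_j\to0.$$

Stirring can be achieved by an arbitrarily $C^\infty$-small perturbation supported in $K$, using any infinite set of unused indices. Indeed, assign each $\psi$ to infinitely many of these indices $j$. Extend $\psi$ from $\Gamma_j$ to a function compactly supported in $\pi^{-1}N_j\cap\operatorname{int}K$, with differential vanishing on the symplectic normal bundle of $\Gamma_j$. Its Hamiltonian vector field is then tangent to $\Gamma_j$. Multiply it by a sufficiently small $s_j>0$.

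**Proposition 5.1.** *If a map $f$ of the form (5.2) is $K$-admissible and stirs $K$, then every power of $f$ is ergodic on $K$.*

*Proof.* **Step 1: reduction to a closed manifold.** Let $K$ correspond to the regular value $\delta$. Take a larger domain $\tilde K$ corresponding to $\tilde\delta<\delta$. On $\tilde K$ choose a smooth function $\Theta$ of $G$ that equals $G-\tilde\delta$ near the boundary, is positive inside, and is constant where $G\ge\delta$. It is $f$-invariant. The double
$$\hat K=\{(x,u)\in\tilde K\times\mathbb R:u^2=\Theta(x)\}$$
is a closed smooth manifold. The map $f\times\mathrm{id}$ preserves it, together with the smooth volume $(\omega^n\wedge du)/d(u^2-\Theta)$.

Invariance of $\Theta$ gives $E_f^u,E_f^s\subset\ker d\Theta$. Hence
$$T\hat K=E_f^u\oplus\big((E_f^c\oplus\mathbb R)\cap T\hat K\big)\oplus E_f^s.$$
By Lemma 4.3(i), high iterates on $\hat K$ are partially hyperbolic and center bunched. The sheet $u>0$ is a copy of $\operatorname{int}\tilde K$. We may therefore use the Burns–Wilkinson theorem and the absolute continuity of the strong foliations.

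The strong leaves through points outside $K$ are those of $F$. By continuity, so are the leaves through $\partial K$. Thus $\operatorname{int}K$ is saturated by both strong foliations.

**Step 2: the trace of an invariant set on $\Gamma_0$.** Let $A\subset\operatorname{int}K$ be measurable and $f^r$-invariant. Let $A^*$ be its set of density points in $\operatorname{int}K$. This Borel set is $f^r$-invariant and is saturated by both strong foliations.

The set $S=A^*\cap\Gamma_0$ is $F^r$-invariant. By Lemma 3.2,
$$S=(\mathbb R/\ell_0\mathbb Z)\times S'\pmod0,$$
where $S'\subset\operatorname{int}D_K$ is invariant under all $\mathcal R_b$.

Take an index $j$ with $\Psi_j|\Gamma_j=s_j\psi$, and a point $x\in\Delta\subset\Gamma_j$. An $F$-orbit meets $\Delta$ at most once, so
$$f^{-k}x=F^{-k}x,\qquad f^kx=F^k(hx)\qquad(k\ge1).$$
The maps $f$ and $F$ agree near $\Gamma_0$, so they have the same local strong leaves through points of $\Gamma_0$. It follows that $x$ lies on the unstable $f$-leaf of $p_-(x)$ and on the stable $f$-leaf of $p_+(hx)$. Therefore
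$$p_-(x)\in S\iff x\in A^*\iff p_+(hx)\in S.$$
By (5.1), the time-$s_j$ map of $\psi$ preserves $(-\tau,\tau)\times S'$ modulo null sets.

The times at which the flow of $\psi$ preserves this set modulo null sets form a closed subgroup of $\mathbb R$. It contains arbitrarily small positive numbers, so it is $\mathbb R$. The indicator function of the set is thus annihilated, as a distribution, by a spanning family of vector fields. Since $\Delta$ is connected, $S$ is null or conull in $\Gamma_0\cap\operatorname{int}K$.

**Step 3: from $\Gamma_0$ to $K$.** Step 2 also applies to $A'=\operatorname{int}K\setminus A$. The density sets of $A$ and $A'$ are disjoint. After exchanging them if necessary, we may assume that $S$ is null.

Let $x\in\Gamma_0\cap\operatorname{int}K$. Near $x$, the local unstable leaves through $\Gamma_0$ are unperturbed, and they smoothly foliate a hypersurface. Since $S$ is null, $A^*$ meets this hypersurface in a null set. The hypersurface is transverse to the stable foliation. By absolute continuity, $A^*$ has measure zero near $x$. Thus every point of $\Gamma_0\cap\operatorname{int}K$ is a density point of $A'$.

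By (A2) and Lemma 3.3, every point of $\operatorname{int}K$ is joined to $\Gamma_0\cap\operatorname{int}K$ by a stable leg followed by an unstable leg. So every point of $\operatorname{int}K$ is a density point of $A'$. Hence $m(A)=0$. ∎

## 6. Proof of the Theorem

Choose domains $K_1\subset K_2\subset\cdots$ exhausting $U_*$, with $K_1$ from Proposition 4.4. Partition the indices $j\ge1$ into infinite sets $J_1,J_2,\dots$. Fix a dense sequence $(u_i)$ in the unit ball of $C(M)$.

Starting from $f_0$, we construct maps $f_k$ of the form (5.2) that are $K_k$-admissible and satisfy (A5). By Lemma 4.3, $f_{k-1}$ is $K_k$-admissible. Admissibility and (A5) persist under small perturbations supported in $K_k$. So we can add Hamiltonians $\Psi_j$, $j\in J_k$, that stir $K_k$ and keep these properties. We require the sum of their $C^k$ norms to be less than $2^{-k}$.

By Proposition 5.1, all powers of $f_k$ are ergodic on $K_k$. Hence there is $n_k$ such that, for all $i,r\le k$,
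$$\Big\|\frac1{n_k}\sum_{l<n_k}u_i\circ f_k^{rl}-\int_Vu_i\,dm\Big\|_{L^1(V)}<\frac1k+4m(V\setminus K_k).\tag{6.1}$$
These finitely many inequalities are $C^0$-open conditions on the map. We take all later perturbations so small that they also hold for the limit.

The sum of all the $\Psi_j$ converges in $C^\infty(M)$ and is flat on $M\setminus U$. Thus $f_k$ converges in $C^\infty$ to a Hamiltonian diffeomorphism $f=F\circ g\circ h$ that agrees with the identity to infinite order on $M\setminus U$. This proves assertion 1.

**Ergodicity.** Conditional expectation onto the $f^r$-invariant sets is an $L^1$ contraction, and it is unchanged by Birkhoff averaging. By (6.1) for $f$, with $k\to\infty$, the conditional expectation of each $u_i$ is constant on $V$. So every power of $f$ is ergodic on $V$.

**Exponents.** Proposition 4.4 gives $f_k$-invariant measures on the compact space $\mathcal L$ satisfying (4.4), all with the same $N$. Let $\nu$ be a weak limit of a subsequence. It is $f$-invariant, projects to $m|V$, and satisfies (4.4) for $f$. By supermultiplicativity,
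$$\frac1{lN}\int\log\mu(Df^{lN}|L)\,d\nu\ge\frac{m_0}2\qquad(l\ge1).$$
Since $\dim L=n$, the number $\mu(Df^{lN}|L)$ is at most the $n$th largest singular value of $Df^{lN}$. By the Oseledets theorem and ergodicity, the $n$th Lyapunov exponent is at least $m_0/2>0$ almost everywhere in $V$. The spectrum of a symplectic map is symmetric, so there are $n$ positive and $n$ negative exponents. This proves assertion 3.

Pesin's theorem now shows that $f|V$ is Bernoulli, which is assertion 2. ∎

**Remark.** The hypothesis $2n\ge6$ makes room for the surface $Z$, along which the four-dimensional neighborhoods of $\Sigma$ are moved and rescaled. In dimension four there is no such room, and the problem remains open there.

## References

[ABC] M.-C. Arnaud, C. Bonatti, S. Crovisier, *Dynamiques symplectiques génériques*, Ergodic Theory Dynam. Systems 25 (2005).

[ABW] A. Avila, J. Bochi, A. Wilkinson, *Nonuniform center bunching and the genericity of ergodicity among $C^1$ partially hyperbolic symplectomorphisms*, arXiv:0812.1540.

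[BC] P. Berger, P. D. Carrasco, *Non-uniformly hyperbolic diffeomorphisms derived from the standard map*, arXiv:1211.3380.

[BFK] M. Brin, J. Feldman, A. Katok, *Bernoulli diffeomorphisms and group extensions of dynamical systems with non-zero characteristic exponents*, Ann. of Math. 113 (1981).

[BW] K. Burns, A. Wilkinson, *On the ergodicity of partially hyperbolic systems*, Ann. of Math. 171 (2010).

[CHPZ] J. Chen, H. Hu, Ya. Pesin, K. Zhang, *The essential coexistence phenomenon in Hamiltonian dynamics*, arXiv:1901.07713.

[CHY] J. Chen, H. Hu, Y. Yang, *A volume preserving nonuniformly hyperbolic diffeomorphism with arbitrary number of ergodic components and close to the identity*, arXiv:2308.00297.

[D] D. Dolgopyat, *Limit theorems for partially hyperbolic systems*, Trans. Amer. Math. Soc. 356 (2004).

[DLS] A. Delshams, R. de la Llave, T. M. Seara, *Geometric properties of the scattering map of a normally hyperbolic invariant manifold*, Adv. Math. 217 (2008).

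[DP] D. Dolgopyat, Ya. Pesin, *Every compact manifold carries a completely hyperbolic diffeomorphism*, Ergodic Theory Dynam. Systems 22 (2002).

[G] A. Givental, *Lagrangian imbeddings of surfaces and unfolded Whitney umbrella*, Funct. Anal. Appl. 20 (1986).

[HPT] H. Hu, Ya. Pesin, A. Talitskaya, *A volume preserving diffeomorphism with essential coexistence of zero and nonzero Lyapunov exponents*, Comm. Math. Phys. 319 (2013).

[K1] A. Katok, *Ergodic perturbations of degenerate integrable Hamiltonian systems*, Math. USSR Izv. 7 (1973).

[K2] A. Katok, *Bernoulli diffeomorphisms on surfaces*, Ann. of Math. 110 (1979).

[LS] F. Le Roux, S. Seyfaddini, *The Anosov–Katok method and pseudo-rotations in symplectic dynamics*, arXiv:2010.06237.

[Ma] K. Marin, *$C^r$-density of (non-uniform) hyperbolicity in partially hyperbolic symplectic diffeomorphisms*, arXiv:1510.06300.

[NT] V. Niţică, A. Török, *An open dense set of stably ergodic diffeomorphisms in a neighborhood of a non-ergodic one*, Topology 40 (2001).

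[Pe] Ya. Pesin, *Characteristic Lyapunov exponents and smooth ergodic theory*, Russian Math. Surveys 32 (1977).

[Po] L. Polterovich, *Hamiltonian loops from the ergodic point of view*, J. Eur. Math. Soc. 1 (1999).
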